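# The Weyl problem for generalized Killing spinors in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth metric of positive Ricci curvature on $S^3$ carries a generalized Killing spinor, or equivalently an orthonormal frame of divergence-free vector fields. This answers a question of Bryant for these metrics. Consequently every closed real-analytic three-manifold of positive Ricci curvature is a hypersurface in a locally hyperkähler four-manifold. The main step is a compactness theorem for such frames, which fails for nonnegative Ricci curvature.

## 1. Introduction

A *generalized Killing spinor* is a nonzero solution of $\nabla_X\psi=\frac12A(X)\cdot\psi$ with $A$ symmetric. Friedrich [Fr] showed that such spinors on a simply connected surface are equivalent to isometric immersions into $\mathbb R^3$. Bayard, Lawn and Roth [BLR] extended this equivalence to all dimensions and codimensions using twisted spinors, and noted that the existence of the spinors is a nontrivial problem.

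In dimension two, existence follows for every metric of positive curvature on $S^2$ from the solution of Weyl's problem by Nirenberg [Ni] and Pogorelov. We prove the three-dimensional counterpart.

A generic three-dimensional metric does not embed in $\mathbb R^4$, even locally. The problem becomes determined if the ambient space may be any hyperkähler four-manifold. In dimension three, unit generalized Killing spinors correspond, up to sign, to oriented orthonormal frames of divergence-free vector fields [MS]. We call these *solenoidal frames*. Bryant proved that every analytic solenoidal frame is induced by an embedding in a hyperkähler four-manifold [Br, Theorem 1]; see also [AMM]. He asked which Riemannian three-manifolds admit such a frame ([Br, Remark 3], restated in [Lin]).

**Previous results.**

- Bryant [Br] proved local existence for analytic metrics. He observed that for positive scalar curvature the system is elliptic and algebraically special Lagrangian.
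- Lin [Lin] found, for every closed oriented Riemannian three-manifold, a divergence-free orthogonal frame whose vectors have a common variable length. This solves the problem after a conformal change of metric.
- Homogeneous examples are studied in [MS, Ar]. Flamencourt and Moroianu [FM] proved that infinitesimal deformations are finite-dimensional when the scalar curvature is positive.

I know of no earlier global existence theorem for all three-dimensional metrics satisfying a curvature inequality.

**Theorem A.** *Every smooth metric on $S^3$ with $\mathrm{Ric}>0$ admits a smooth solenoidal frame, and hence a generalized Killing spinor. The tensor $A$ can be chosen invariant under all orientation-preserving isometries.*

**Corollary B.** *Every closed connected real-analytic Riemannian three-manifold $M$ with $\mathrm{Ric}>0$ embeds isometrically as a hypersurface in a Ricci-flat four-manifold $M\times(-\varepsilon,\varepsilon)$ whose universal cover is hyperkähler.*

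**Theorem C.** *Let $M^3$ be closed, connected and oriented, and let $g_j\to g$ smoothly. Let $e^{(j)}$ be solenoidal frames for $g_j$ in a fixed homotopy class of framings, with tensors $A_j$. A subsequence converges smoothly if either*

*(a) $\mathrm{scal}_g>0$ and $\int_M|\operatorname{tr}A_j|$ is bounded, or*

*(b) $\mathrm{Ric}_g>0$.*

Section 6 shows that (b) fails on $S^2\times S^1$. Whether Theorem A holds for all metrics of positive scalar curvature remains open.

**Method.** The graph of a solenoidal frame has bounded mean curvature in the frame bundle. Following the work of Warren and Yuan [WY] on $\sigma_2(D^2u)=1$, we combine a Sobolev inequality on the graph with a Jacobi inequality, in the trace form of [Q, SY].

Here there is no potential $u$, and two new degenerations must be excluded. First, a fibre of the frame bundle might bubble off. Section 3 excludes this by a capacity argument and an integral formula in the spirit of Herglotz. Second, the frame might spin rapidly about the normals of a stack of nearly minimal surfaces. Section 4 averages over this rotation and obtains a stability inequality incompatible with $\mathrm{Ric}>0$. Ricci flow and degree theory then give Theorem A.

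## 2. The basic identities

Put $s=\mathrm{scal}/2>0$ and $\mathcal K=sI-\mathrm{Ric}$. Constants $c,C$ are uniform over $C^\infty$-compact families of metrics. The symbol $\asymp$ denotes comparability up to such constants.

An oriented orthonormal frame $e$, viewed as an isometry $\mathbb R^3\to T_xM$, defines a tensor $A$ by
$$\nabla_Xe_i=AX\times e_i .$$
Up to a sign convention this is the tensor in the spinor equation. For an oriented orthonormal basis $E_i$, put $\tau=\sum E_i\times AE_i$. Then $\operatorname{div}e_i=\langle\tau,e_i\rangle$, so $e$ is solenoidal exactly when $A$ is symmetric.

Let $T=\operatorname{cof}A$, so that $T(X\times Y)=AX\times AY$. Computing $R(X,Y)e_i$ gives
$$\nabla_iA_{jk}-\nabla_jA_{ik}=\epsilon_{ijl}S_{lk},\qquad S=T-\mathcal K. \tag{2.1}$$
Contracting with $\epsilon_{ijk}$ gives, for every frame,
$$\operatorname{div}\tau=\sigma_2(A)-s. \tag{2.2}$$

Now let $A$ be symmetric, and put $H=\operatorname{tr}A$ and $P=HI-A$. Equation (2.2), the other contraction of (2.1), and the Ricci identity give
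$$\sigma_2(A)=s,\qquad \operatorname{div}P=0,\qquad \operatorname{div}T=O(|A|),\qquad PA=sI-T. \tag{2.3}$$
Thus $H^2=|A|^2+2s>0$. Reversing the orientation and replacing $e$ by $-e$ if necessary, we assume $H>0$.

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of $A$, and put $p_i=H-\lambda_i$. The numbers $x_i=\lambda_i/H$ satisfy $\sum x_i=1$ and $\sum x_i^2<1$. Hence $-\frac13<x_i<1$, and so $0<P<\frac43H$. Define
$$a=s+\lambda_2^2,\quad V=\det P=sH-\det A,\quad \ell=\log H,\quad Lf=\operatorname{div}(P\nabla f),$$
and write $|\nabla f|_P^2=\langle P\nabla f,\nabla f\rangle$. For distinct $i,j,k$ we have $p_jp_k=s+\lambda_i^2$. It follows that
$$\begin{gathered}p_1\asymp p_2\asymp\lambda_3\asymp H,\qquad p_3\asymp a/H,\qquad V\asymp aH,\\ |\lambda_1|\le\lambda_2,\qquad \sqrt a\asymp1+\lambda_2-\lambda_1,\qquad |T|\le C\sqrt{HV}.\end{gathered} \tag{2.4}$$

**Lemma 2.1.** *In a fixed homotopy class, $\int V\le C\int H$.*

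*Proof.* Fix a reference frame in the class, with bounded tensor $A^0$. The two frames differ by a null-homotopic map to $SO(3)$, whose Jacobian is $\det(A-A^0)$. So $\int\det(A-A^0)=0$, and
$$\int V\le C\int(H+|T|)\le C\int H+\tfrac12\int V.\qquad\square$$

**Lemma 2.2.** *If $H\le K$ on a small ball $B_r$, then $|\nabla^iA|\le C_{i,K}r^{-i}$ on $B_{r/2}$. Solenoidal frames of class $C^4$ are smooth, and they are analytic if $g$ is.*

*Proof.* Differentiate $\sigma_2(A)=s$ twice and exchange indices using (2.1). This gives an elliptic system
$$P^{ij}\nabla_i\nabla_jA=\mathcal F(x,A,\nabla A),$$
where $\mathcal F$ is polynomial in $(A,\nabla A)$ and at most quadratic in $\nabla A$. By elliptic regularity, only the estimate for $i=1$ needs proof.

If it fails, rescale at a maximum of $\operatorname{dist}(\cdot,\partial B_r)|\nabla A|$. By $W^{2,p}$ estimates and (2.1), the tensors subconverge in $C^1_{\rm loc}(\mathbb R^3)$ to a bounded nonconstant Hessian $D^2u$, with $\sigma_2(D^2u)$ a positive constant. Since $\sqrt{\sigma_2}$ is concave, this contradicts the Evans–Krylov estimate on large balls [GT]. $\square$

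At a point, use an oriented eigenbasis $E_1,E_2,E_3$ ordered as above. Let $|\nabla A|'$ be the norm of all components of $\nabla A$ except $\nabla_3A_{33}$. Put
$$b_1=\nabla_1A_{23},\quad b_2=\nabla_2A_{31},\quad b_3=\nabla_3A_{12},\quad \mathcal R=\sum_{i<j}\sec(E_i,E_j)(\lambda_i-\lambda_j)^2 .$$
Since $T$ is diagonal in this basis, (2.1) gives
$$b_1-b_2=S_{33}\ \text{ and cyclically},\qquad \nabla_iA_{ik}=\nabla_kA_{ii}+O(1)\quad\text{(no sum)}. \tag{2.5}$$

**Lemma 2.3 (Jacobi inequality).** *For large $C_0$, the equation $H\gamma^2=L\ell+C_0V$ defines a positive function $\gamma$, and*
$$a+H^{-2}|\nabla A|'^2+aH^{-4}|\nabla A|^2+H^{-1}|\nabla\ell|_P^2\le C\gamma^2. \tag{2.6}$$
*Moreover*
$$H\,L\ell\ge\tfrac12(\nabla_3A_{11}-\nabla_3A_{22})^2+2\sum b_i^2-\langle T,S\rangle+\mathcal R-CH\gamma. \tag{2.7}$$
*On the round sphere, (2.7) holds without its last term.*

*Proof.* By (2.1), $\Delta A_{jk}=\nabla_i\nabla_jA_{ik}+\epsilon_{ijl}\nabla_iS_{lk}$. Contract this with $A_{jk}$. The first term gives $\langle A,\nabla^2H\rangle+\mathcal R$. The second gives $-\langle T,S\rangle+O(H)$, as one sees by differentiating $\epsilon_{ijl}A_{jk}T_{lk}=0$. The Laplacian of $H^2=|A|^2+2s$ therefore yields
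$$LH=|\nabla A|^2-|\nabla H|^2-\langle T,S\rangle+\mathcal R+O(H).$$
With $t^k_i=\nabla_kA_{ii}$, (2.5) turns this into
$$H\,L\ell=\sum_kq_k(t^k)+2\sum b_i^2-\langle T,S\rangle+\mathcal R+O(H+|\nabla A|'), \tag{2.8}$$
where
$$q_k(t)=t_k^2+3t_\perp^2-(2-x_k)\Big(\sum_i t_i\Big)^2,\qquad t_\perp^2=\sum_{i\ne k}t_i^2 .$$

Suppose first that $\sum p_it_i=0$, that is, $\sum t_i=\sum x_it_i$. For $\mu>0$, Cauchy–Schwarz gives
$$\Big(\sum t_i\Big)^2\le\Big(x_k^2+\frac{1-x_k^2}{\mu}\Big)(t_k^2+\mu t_\perp^2).$$
With $y=1+x_k-x_k^2\ge\frac59$, this says
$$q_k(t)\ge(3-\mu)t_\perp^2+\frac{p_k}{H}\,\frac{(\mu-1)y-1}{\mu}\,(t_k^2+\mu t_\perp^2).$$
Taking $\mu=29/10$ gives $q_k\ge c(t_\perp^2+p_kH^{-1}|t|^2)$. For $k=3$ we have $y\ge1$, and $\mu=2$ gives $q_3\ge t_\perp^2\ge\frac12(t_1-t_2)^2$.

In fact $\sum_i p_it^k_i=\nabla_ks$. Changing $t_1^k$ by $O(1/H)$ restores the constraint and changes $q_k$ by $O(1+|\nabla A|/H)$. Also $|\langle T,S\rangle|+|\mathcal R|\le CaH^2$. Absorbing the errors in (2.8), we get
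$$H\,L\ell\ge c\big(|\nabla A|'^2+aH^{-2}|\nabla A|^2\big)-CaH^2 .$$
By (2.4) this proves (2.6). All the errors are then $O(H\gamma)$, which proves (2.7). They vanish when the curvature is constant. $\square$

Integrating the definition of $\gamma$ gives
$$\int H\gamma^2=C_0\int V. \tag{2.9}$$

## 3. Proof of Theorem C(a)

We usually omit the index $j$. By hypothesis, Lemma 2.1 and (2.9), the integrals of $H$, $V$ and $|\nabla\ell|_P^2$ are bounded. By Lemma 2.2 it suffices to bound $\max\ell$.

Give the frame bundle the metric that is $sg$ horizontally and standard on the fibres. The graph of $e$ inherits the metric $sI+A^2=\operatorname{cof}P$. Its volume density is $V$ and its Laplacian is $V^{-1}L$.

By (2.3), $\operatorname{div}(PA)=O(H)$, and also $\operatorname{tr}(PA^2)\le3V$. Thus $L$ applied to any local coordinate of the frame bundle is $O(V)$, so the graph has bounded mean curvature. The Hoffman–Spruck Sobolev inequality [HS] therefore gives $\varepsilon_1>0$ such that
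$$\Big(\int f^6V\Big)^{1/3}\le C\int|\nabla f|_P^2\qquad\text{whenever }\int_{\operatorname{supp}f}V\le\varepsilon_1. \tag{3.1}$$
All balls in $M$ below have radius at most a small fixed $r_0$.

**Lemma 3.1.** *There is $\varepsilon_0>0$, independent of $k$ and $r$, with the following property. If $\int_{B_r}V\le\varepsilon_0$ and $\int_{B_r\cap\{\ell>k\}}H\le\varepsilon_0r^3$, then $\ell\le k+1$ on $B_{r/2}$.*

*Proof.* By (2.6), for small $c$ the function $h=(1-e^{-c(\ell-k)})_+$ satisfies $Lh\ge-CV$ weakly. Solve $Lh_0=-CV$ on $B_r$ with zero boundary values. Stampacchia's truncation argument and (3.1) give $0\le h_0\le C\varepsilon_0^{2/3}$.

The function $h_1=(h-h_0)_+$ is $L$-subharmonic. Use Caccioppoli's inequality, (3.1), $H\le CV$ and $P\le\frac43H$. For $p\ge1$ and $r'<r''\le r$ they give
$$\Big(\int_{B_{r'}}h_1^{6p}H\Big)^{1/3}\le\frac{Cp^2}{(r''-r')^2}\int_{B_{r''}}h_1^{2p}H .$$
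Moser iteration gives $\sup_{B_{r/2}}h_1^2\le Cr^{-3}\int_{B_r}h_1^2H\le C\varepsilon_0$. So $h\le1-e^{-c}$ on $B_{r/2}$ if $\varepsilon_0$ is small. $\square$

For compact $Z\subset M$, let $\operatorname{cap}Z=\inf\{\|\phi\|^2_{W^{1,2}(M)}:\phi\ge1\text{ on }Z\}$.

**Lemma 3.2.** *If $\ell\le k$ outside $Z$, then for $C_1\operatorname{cap}Z\le r\le r_0/2$,*
$$\int_{B_r}H\le C_kr^3,\qquad\int_{B_r\cap Z}H\le C_kr^2\operatorname{cap}Z .$$

*Proof.* Test $\operatorname{div}P=0$ with $r\nabla r$. This gives $(2-Cr^2)\int_{B_r}H\le\frac43r\int_{\partial B_r}H$. Hence $\int_{B_\rho}H\le C(\rho/r)^{3/2}\int_{B_r}H$ for $\rho\le r$, at every centre.

It follows that the measure $\mu=H1_{Z\cap B_{r/2}}\,dv$ has potential $U=(1-\Delta)^{-1}\mu\le Cr^{-1}\int_{B_r}H$. If $\phi\ge1$ on $Z$, then $\mu(M)\le\|\phi\|_{W^{1,2}}(\int U\,d\mu)^{1/2}$. Therefore
$$\int_{Z\cap B_{r/2}}H\le\frac{C\operatorname{cap}Z}{r}\int_{B_r}H. \tag{3.2}$$
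So $\bar H(r)=r^{-3}\int_{B_r}H$ satisfies $\bar H(r/2)\le Ce^k+\frac12\bar H(r)$ for $r\ge C_1\operatorname{cap}Z$. Iterate from $r_0$, and then apply (3.2) again. $\square$

Suppose now that $\max\ell_j\to\infty$. We pass to subsequences freely.

**Step 1: for some fixed $k$, $\operatorname{cap}\{\ell_j\ge k\}\to0$.**

Push the measures $V\,dv$ and $|\nabla\ell|_P^2\,dv$ forward by $\ell$ to measures $\mu_j$ and $\mathcal E_j$ on $\mathbb R$. They converge vaguely to finite measures $\mu$ and $\mathcal E$.

Take $k$ with $\mu[k,\infty)<\varepsilon_1$. For $K>k$ put $K'=(k+K)/2$ and $f=\min(\ell-k,K-\ell)_+$. Testing $L\ell\ge-C_0V$ with $f$ gives
$$\int|\nabla f|_P^2\le2\mathcal E_j[K',K]+C_0\int fV .$$
For large $j$, (3.1) and Hölder's inequality then give
$$\int|\nabla f|_P^2\le4\mathcal E_j[K',K]+C\mu_j[k,K]^{5/3}.$$
Let $j\to\infty$ and then $K\to\infty$. Using (3.1) once more, we obtain for $k'>k$
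$$\mathcal E(k,\infty)\le C\mu[k,\infty)^{5/3},\qquad(k'-k)^6\mu[k',\infty)\le C\mu[k,\infty)^5 .$$
By Stampacchia's iteration lemma, $\mu$ vanishes on a half-line, and hence so does $\mathcal E$.

For large fixed $k$, consider $\min((\ell-k+1)_+,1)$. It vanishes on half of $M$ by Chebyshev's inequality. Its gradient tends to zero in $L^2$, because $P\ge c_k$ where $\ell\le k$. Poincaré's inequality proves the claim.

**Step 2: comparison of two capacities.**

Let $\Sigma$ be the finite set of atoms of mass at least $\varepsilon_0$ of $\lim V\,dv$. By Step 1 and Lemma 3.2, $\int_{\{\ell\ge k\}}H\to0$. By Lemma 3.1, eventually $\ell\le k+1$ on each compact subset of $M\setminus\Sigma$.

Choose a smooth $\beta:M\to[0,1]$ with large positive Hessian near $\Sigma$. Put
$$f=\ell+\beta-k,\qquad Z(t)=\{f\ge t\},\qquad r_j=\operatorname{cap}Z(3).$$
Then $0<r_j\to0$. For large $j$ we have $Lf\ge0$ on $\{2<f\le8\}$, since this set lies near $\Sigma$ and $V\le C_kH$ on it.

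Let $0\le\phi\le1$ equal $1$ on $Z(8)$. Testing with $(1-\phi)^2(f-2)_+$ shows that $h=(1-\phi)(f-2)_+$ satisfies $\|h\|_{W^{1,2}}\le C_k\|\phi\|_{W^{1,2}}$. Since $\phi+h\ge1$ on $Z(3)$,
$$r_j\le C_k\operatorname{cap}Z(8). \tag{3.3}$$

**Step 3: every blow-up at scale $r_j$ is constant.**

Choose any points $x_j$ and use the coordinates $y\mapsto\exp_{x_j}(r_jy)$. Write $A_j$ as a matrix in a radially parallel frame, without rescaling its values. We claim that, along a subsequence,
$$A_j\to A_0\ \text{ in }L^1_{\rm loc}(\mathbb R^3),\qquad A_0\text{ constant},\qquad\operatorname{tr}A_0\le e^{k+3}. \tag{3.4}$$

By Lemma 3.2, $H_j$ is bounded in $L^1_{\rm loc}(dy)$. The measures $V\,dv$, pushed forward to these coordinates, have a finite vague limit. Apply Lemmas 3.2 and 3.1 on far-away balls of a fixed large $y$-radius. They show that eventually $\ell_j\le k+4$ on each compact set outside some fixed ball.

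There $A_j$ converges smoothly, by Lemma 2.2. By (2.1) the limit is a bounded Hessian $D^2u$ with $\sigma_2(D^2u)=s_0:=\lim s(x_j)$.

Li, Li and Yuan [LLY, Theorem 2.1] proved the following. An exterior solution, with bounded Hessian, of a smooth concave uniformly elliptic equation in $\mathbb R^3$ is a quadratic polynomial plus $O(|y|^{-1})$, with corresponding decay of all derivatives. Our equation is concave and uniformly elliptic on the range of $D^2u$. So $D^2u=A_0+O(|y|^{-3})$ for a constant matrix $A_0$ with $\sigma_2(A_0)=s_0$.

Extend $u$ smoothly and arbitrarily to $\mathbb R^3$, and fix a large $R$. Apply the divergence theorem on $\{|y|<R\}$ to $P_jA_0y$ and to $T_jy$. By (2.3),
$$\int\langle P_j,A_0\rangle\,dy=\oint\langle P_jA_0y,n\rangle+o(1),\qquad\int\sigma_2(A_j)\,dy=\oint\langle T_jy,n\rangle+o(1).$$
In the second formula the error is at most $C_R\int(r_jH_j+r_j^2|T_j|)\,dy$. It tends to zero because
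$$\int|T_j|\,dy\le C\Big(\int H_j\,dy\Big)^{1/2}\Big(r_j^{-3}\int_MV\,dv\Big)^{1/2}=O(r_j^{-3/2}).$$

The same two formulas hold exactly for $D^2u$, and the boundary terms converge. Since $\sigma_2(A-A_0)=\sigma_2(A)-\langle P,A_0\rangle+s_0$, we obtain
$$\lim_j\int_{|y|<R}\sigma_2(A_j-A_0)=\int_{|y|<R}\sigma_2(D^2u-A_0)=\oint\langle\operatorname{cof}(D^2u-A_0)y,n\rangle=O(R^{-3}).$$

The quadratic form $\sigma_2$ on symmetric matrices is Lorentzian. On the sheet $\{\sigma_2=s_0,\ \operatorname{tr}>0\}$ of its hyperboloid,
$$-\sigma_2(A-A_0)\ge c\min(|A-A_0|,|A-A_0|^2).$$
For $A_j$ this holds with an error $o(1)H_j$. Letting $R\to\infty$ proves the convergence in (3.4). The trace bound follows because $\operatorname{vol}Z(3)\le Cr_j^3$ by the Sobolev inequality on $M$.

**Step 4: conclusion.**

Fix $\sigma>0$. For large $j$, every $x\in Z(8)$ satisfies $\int_{B_{\sigma r_j}(x)}V>\varepsilon_0$. Otherwise, apply (3.4) at a sequence of exceptions $x_j$, and then Lemma 3.1 at level $k+4$. This gives $\ell(x_j)\le k+5$, contradicting $x_j\in Z(8)$.

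Thus $Z(8)$ is covered by at most $C/\varepsilon_0$ balls of radius $2\sigma r_j$. Hence $\operatorname{cap}Z(8)\le C\sigma r_j$ with $C$ independent of $\sigma$. For small $\sigma$ this contradicts (3.3). $\square$

## 4. Proof of Theorem C(b)

By part (a), it suffices to rule out $m=m_j=\int H_j\to\infty$. Let $\mathbb P=H\,dv/m$, with expectation $\mathbb E$. Lemma 2.1, (2.9) and Cauchy–Schwarz give
$$\mathbb E\gamma^2\le C,\qquad\mathbb E H^{-1}\to0,\qquad\int\gamma\,dv=O(\sqrt m). \tag{4.1}$$

### 4.1. A stability inequality

Put $\varrho=p_3/H\asymp a/H^2$. By (2.6) and (4.1), $\varrho\to0$ in probability. Fix $\varrho_0>0$ so that $\lambda_2\le\lambda_3/2$ where $\varrho\le3\varrho_0$, and put $\Omega=\{\varrho<\varrho_0\}$. Let $\xi$ be a smooth cutoff equal to $1$ on $[0,\varrho_0]$ and to $0$ on $[2\varrho_0,\infty)$.

Where $\varrho<3\varrho_0$, the top unit eigenvector $\nu$ of $A$ is smooth up to sign. In an oriented orthonormal frame $(E_1,E_2,\nu)$, put
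$$z=\tfrac12(A_{11}-A_{22})+iA_{12},\qquad w=z+iH^{-1}D_3z .$$
Here $z$ is a section of the square of the complex line bundle $\nu^\perp$, and $D$ is the induced connection. Explicitly, $D_kz=\frac12(\nabla_kA_{11}-\nabla_kA_{22})+i\nabla_kA_{12}$. Reversing $\nu$ and $E_2$ conjugates $z$ and $w$.

The function $|z|=(\lambda_2-\lambda_1)/2$ is defined on all of $M$, and $1+|z|\asymp\sqrt a$. Write $D_hz=(D_1z,D_2z)$. By (2.6),
$$|\nabla\nu|+|\nabla\varrho|+H^{-1}|Dz|\le C\gamma. \tag{4.2}$$

For $k=1,2$, use $\sum_i p_i\nabla_kA_{ii}=\nabla_ks$ together with $p_1-p_2=2|z|$ and $p_3\le2\lambda_2$. This gives $|\nabla_kp_3|\le C\sqrt a\,\gamma$. By (2.5), $D_1z-iD_2z=\frac12(\nabla_1+i\nabla_2)p_3+O(1)$. Hence
$$|\nabla_1p_3|+|\nabla_2p_3|+|D_1z-iD_2z|\le C\sqrt a\,\gamma. \tag{4.3}$$

**Lemma 4.1.** *For $\Lambda\ge2$,*
$$\int_{\Omega\cap\{|z|<\Lambda\}}\frac{H|D_hz|^2}{1+|z|^2}\le Cm\log\Lambda .$$

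*Proof.* Put $b(t)=\log(1+\min(t,\Lambda^2))$ and
$$\alpha=\langle A\,\cdot\,,\nu\rangle=\lambda_3\nu^\flat,\qquad\omega=b(|z|^2)|z|^{-2}\operatorname{Im}(\bar zDz).$$
Both forms change sign with $\nu$, so $\xi(\varrho)\alpha\wedge\omega$ is a global Lipschitz form. By (2.1),
$$d\alpha(X,Y)=\langle S(X\times Y),\nu\rangle+\langle AY,\nabla_X\nu\rangle-\langle AX,\nabla_Y\nu\rangle .$$
We have $|S\nu|\le Ca$ and $\nabla\nu\perp\nu$, and $H\asymp\sqrt a$ where $d\xi\ne0$. Therefore $|d(\xi\alpha)|\le C\sqrt a\,\gamma$. Also $|\omega|\le CH\gamma a^{-1/2}\log\Lambda$. Stokes' theorem and (4.1) give $|\int\xi\alpha\wedge d\omega|\le Cm\log\Lambda$.

The curvature of $D$ is $O(1+|\nabla\nu|^2)$, so
$$d\omega(E_1,E_2)=2b'(|z|^2)\operatorname{Im}(\overline{D_1z}\,D_2z)+O(\gamma^2\log\Lambda).$$
Conclude using (4.3) and the identity $|D_hz|^2=|D_1z-iD_2z|^2-2\operatorname{Im}(\overline{D_1z}\,D_2z)$. $\square$

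Let $\chi_\Lambda(t)$ equal $1$ for $t\le\sqrt\Lambda$, equal $0$ for $t\ge\Lambda$, and be affine in $\log t$ in between. Put $\eta=\chi_\Lambda(|z|)$. Then
$$\int|\nabla\eta|_P^2\le Cm/\log\Lambda .$$
Indeed, Lemma 4.1 bounds the horizontal derivatives on $\Omega$. The derivative along $\nu$ is bounded using (4.2) and $p_3\asymp a/H$. Outside $\Omega$ use $1+|z|\asymp H$ and $|\nabla A|\le CH\gamma$.

Integrating by parts and using Cauchy–Schwarz, we get
$$\int\eta\,L\ell\le Cm/\sqrt{\log\Lambda}. \tag{4.4}$$

We now evaluate (2.7) on $\Omega\cap\{|z|\le\Lambda\}$, allowing errors to depend on $\Lambda$. In the eigenbasis $z$ is real, and
$$(\lambda_1,\lambda_2,\lambda_3)=(z,-z,H)+O(1/H),\qquad T=\operatorname{diag}(-zH,zH,0)+O(1).$$
Write $w=w_1+iw_2$. By definition $\nabla_3A_{11}-\nabla_3A_{22}=2Hw_2$ and $b_3=H(z-w_1)$. By (2.5), both $b_1$ and $b_2$ equal $-Hw_1+O(1)$. Finally $\langle T,S\rangle=2z^2H^2+O(H)$ and $\mathcal R=H^2\mathrm{Ric}(\nu,\nu)+O(H)$. Thus
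$$L\ell\ge H\big(\mathrm{Ric}(\nu,\nu)+Q(z,w)\big)-C_\Lambda\gamma, \tag{4.5}$$
where $Q$ is the invariant form of $6w_1^2-4zw_1+2w_2^2$:
$$Q(z,w)=2|w|^2+4\frac{(\operatorname{Re}\bar zw)^2}{|z|^2}-4\operatorname{Re}\bar zw,\qquad Q(0,w)=2|w|^2 .$$
The function $Q$ is lower semicontinuous, convex in $w$, and at least $-|z|^2$.

On $\operatorname{supp}\eta\setminus\Omega$ we have $L\ell\ge-C_0V\ge-C_\Lambda$. Also $\mathbb E[1_\Omega\eta]\ge1-C/\Lambda-o(1)$. Since $\mathrm{Ric}\ge c>0$, (4.1), (4.4) and (4.5) imply
$$\limsup_{\Lambda\to\infty}\ \limsup_{j\to\infty}\ \mathbb E\big[1_\Omega\chi_\Lambda(|z|)Q(z,w)\big]<0. \tag{4.6}$$

Although $Q$ changes sign, its averages over circles centred at its second argument are nonnegative:
$$\frac1{2\pi}\int_0^{2\pi}Q(W+Ue^{i\theta},W)\,d\theta=2(|W|^2-|U|^2)_+ . \tag{4.7}$$
To see this, write $Q(z,W)=4\operatorname{Re}(W(\bar W-\bar z))+2\operatorname{Re}(W^2\bar z/z)$. The first term has mean zero. For the second, a geometric series shows that the mean of $(1+\bar v)/(1+v)$ over $|v|=r$ is $(1-r^2)_+$.

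We will contradict (4.6) by showing that, in the limit, $z$ travels uniformly around such circles.

### 4.2. Horizontal transport

Use a finite partition of unity on the projectivized cotangent bundle. It suffices to treat the measure $\mathbb P_\phi=\phi(x,\nu)1_\Omega\mathbb P$, where $\phi\ge0$ has compact support in
$$\mathcal O=\{x\text{ in a coordinate cube},\ \nu_3\ne0\},\qquad\nu_i=\langle\nu,\partial_i\rangle .$$
Orient $\nu$ by $\nu_3>0$, and write vectors in these coordinates. Choose $E_1$ along $\partial_1-(\nu_1/\nu_3)\partial_3$, so that $z$ becomes a function.

Choose cutoffs $\zeta_1,\kappa_1\in C_c^\infty(\mathcal O)$, with $\zeta_1=1$ near $\operatorname{supp}\phi$ and $\kappa_1=1$ near $\operatorname{supp}\zeta_1$. Put $\kappa=\kappa_1(x,\nu)\xi(\varrho)$ and $u=e^{-1}\nu\in\mathbb R^3$. For every vector $X$,
$$AX\times\nu=\nabla_X\nu-e\,X(u). \tag{4.8}$$
In particular $|\nabla u|\le C\gamma$.

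Call a sequence of functions $G$ on $\mathbb R^3$ *slow* if $\int|\partial_3G|\,dx=o(m)$. By (4.1) and (4.2), $\kappa$ times any smooth function of $(x,\nu,u)$ is slow.

Now let $X=\partial_1-\kappa(\nu_1/\nu_3)\partial_3$ on $\mathbb R^3$, with flow $\varphi_t$. This flow translates $(x_1,x_2)$ and maps $x_3$-lines diffeomorphically onto $x_3$-lines. It therefore preserves total variation along these lines. So *if $G$ is slow, then $G\circ\varphi_\delta$ is slow*.

Let $\Gamma$ denote the Christoffel symbols. For fixed $\delta>0$ the functions
$$F_\delta=\kappa\,\Gamma(X,\nu)+\frac{(\kappa\nu)\circ\varphi_\delta-\kappa\nu}{\delta},\qquad G_\delta=\frac{(\kappa u)\circ\varphi_\delta-\kappa u}{\delta}$$
are thus bounded and slow.

**Lemma 4.2.** *For every $\epsilon>0$,*
$$\lim_{\delta\to0}\ \limsup_j\ \mathbb P_\phi\big(|AX\times\nu-F_\delta+eG_\delta|>\epsilon\big)=0 .$$

*Proof.* Fix $\Lambda$ and put $\rho=\zeta_1\,\xi(2\varrho)\,\chi_\Lambda(|z|)\,H$. On $\{\rho>0\}$ we have $\kappa=1$ and $X\perp\nu$. Let $f=(\gamma+|D_hz|)1_{\{\rho>0\}}$. By Lemma 4.1, $\int fH\le C_\Lambda m$. By (2.6) and (4.2), $|\operatorname{div}(\rho X)|\le C_\Lambda fH$.

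Write $\varphi_t^*(\rho\,dx)=\rho_t\,dx$. Then
$$\int\sup_{0\le t\le\delta}|\rho_t-\rho|\,dx\le\delta\int|\operatorname{div}(\rho X)|\,dx\le C_\Lambda\delta m .$$
Discard a set of $\rho\,dx$-measure at most $C_\Lambda\delta m$, so that on the remainder $\rho_t\ge\rho/2>0$ for $0\le t\le\delta$. On the remainder, $I=\int_0^\delta f\circ\varphi_t\,dt$ satisfies $\int I\rho\,dx\le C_\Lambda\delta m$.

Along these trajectories $x,\nu,e,z$ and $p_3$ vary by $O_\Lambda(I)$, by (4.2) and (4.3). Hence so does
$$AX\times\nu=-i|X|\,(z+p_3/2)\in\nu^\perp\cong\mathbb C. \tag{4.9}$$
More precisely, $e$ varies by $O_\Lambda(\delta)$, while the total variation of $u$ is $O(I)$. Averaging (4.8) over the trajectory therefore gives $AX\times\nu=F_\delta-eG_\delta+O_\Lambda(I)$.

Finally, $\rho=H$ outside a set of $\mathbb P_\phi$-measure $C/\Lambda+o(1)$. Let $j\to\infty$, then $\delta\to0$, then $\Lambda\to\infty$. $\square$

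### 4.3. Averaging

The flow of $Y=(H\sqrt{\det g})^{-1}\partial_3$ preserves $\mathbb P$ within the cube. Choose an initial point according to $\mathbb P_\phi$, and follow this flow over a fixed time interval $[-N,N]$. The following statements hold in probability as $j\to\infty$.

1. The variation of each slow function tends to zero, since its expectation is at most $2Nm^{-1}\int|\partial_3G|\,dx$. The same holds for $\min(\varrho,\varrho_0)$. So the trajectory stays in the cube, $x$ and $\nu$ become constant, and $\varrho\to0$ uniformly. In particular $H\to\infty$ uniformly.

2. The integral $\int\gamma^2dt$ is bounded. Since $|z|+|\dot z|\le C\gamma$, the path $z$ is bounded in $W^{1,2}$. By Lemma 4.1, $D_hz$ is then bounded in $L^2$.

3. Put $\vartheta=\nu_3/\sqrt{\det g}>0$. Then $Y=H^{-1}(\vartheta\nu+Y_h)$ with $Y_h\perp\nu$ bounded. Consequently
$$\dot e_i=(\vartheta\nu+o(1))\times e_i,\qquad w=z+i\dot z/\vartheta+o(1)\ \text{ in }L^2 . \tag{4.10}$$

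The laws of $(x,\nu,e(\cdot),z(\cdot))$ are therefore tight for locally uniform convergence. Pass to a limit law, with expectation $\mathbb E_\infty$. It is invariant under time translation, because $\mathbb P$ is invariant and $\phi1_\Omega$ becomes constant along trajectories.

In the limit, $e(t)$ rotates about $\nu$ with angular velocity $\vartheta$. For fixed $\delta$, the bounded functions $F_\delta$ and $G_\delta$ become constant in $t$. Apply Lemma 4.2 at each time, and use (4.9), where $p_3\to0$. As $\delta\to0$, this shows that $z|_{[-N,N]}$ is almost surely a limit in measure of complex linear combinations of $1$ and $e^{i\vartheta t}$. Finite-dimensional subspaces are closed, so
$$z(t)=W+Ue^{i\vartheta t},\qquad z+i\dot z/\vartheta=W,$$
with random constants $W$ and $U$.

By translation invariance, the law of $(W,U)$ is invariant under rotations of $U$. By Fatou's lemma, $\mathbb E_\infty(|W|^2+|U|^2)=\mathbb E_\infty|z(0)|^2<\infty$.

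The integrand $\chi_\Lambda(|z|)Q(z,w)$ is bounded below, lower semicontinuous, and convex in $w$. Its integral over $t\in[0,1]$ is therefore lower semicontinuous under uniform convergence of $z$ and weak $L^2$ convergence of $w$ [Io]. The invariance of $\mathbb P$, (4.10), Skorokhod's representation and Fatou's lemma now give
$$\liminf_j\ \mathbb E\big[\phi1_\Omega\chi_\Lambda(|z|)Q(z,w)\big]\ge\mathbb E_\infty\big[\chi_\Lambda(|W+U|)\,Q(W+U,W)\big].$$
As $\Lambda\to\infty$, dominated convergence and (4.7) show that the right side tends to $2\,\mathbb E_\infty(|W|^2-|U|^2)_+\ge0$. Summing over the partition of unity contradicts (4.6). This proves Theorem C. $\square$

## 5. Existence

On the unit round sphere, fix a Hopf frame $e^0$ with $A=I$. It corresponds to a Killing spinor.

**Proposition 5.1.** *On the unit round sphere, every solenoidal frame homotopic to $e^0$ with $H>0$ has $A=I$.*

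*Proof.* Here $s=3$, and $S=T-I$ is traceless. Thus
$$\langle T,S\rangle=|S|^2=6-2H\det A,\qquad\mathcal R=2H^2-18 .$$
By (2.5), $2\sum b_i^2\ge\frac23|S|^2$. So (2.7) gives
$$L\ell\ge\tfrac23\det A+2H-20/H .$$
The homotopy assumption gives $0=\int\det(A-I)=\int(\det A+H-4)$. Integrating the inequality, we find
$$0\ge\int\frac{4(H-3)(H+5)}{3H}.$$
But $H^2\ge3\sigma_2(A)=9$, with equality only if $A=I$. $\square$

**Proof of Theorem A.** Let $G$ be the group of orientation-preserving isometries of $g$. By Hamilton's theorem [Ha], the normalized Ricci flow preserves $\mathrm{Ric}>0$ and converges smoothly to a round metric. It also preserves isometries. So there is a smooth path of $G$-invariant metrics $g_t$ with $\mathrm{Ric}>0$, where $g_0$ is a unit round metric and $g_1=g$.

The group $G$ acts on the Hopf frame $e^0$ of $g_0$ through a homomorphism $\pi:G\to SO(3)$. Let $e^0_t$ be the polar orthonormalization of $e^0$ with respect to $g_t$. Let $\mathcal G$ be the Banach Lie group of null-homotopic $C^{4,\alpha}$ maps $R:S^3\to SO(3)$ satisfying $R(hx)=\pi(h)R(x)\pi(h)^{-1}$ for $h\in G$. The constant maps in $\mathcal G$ form the centralizer $Z$ of $\pi(G)$, with Lie algebra $\mathfrak z\subset\mathbb R^3$.

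Put $\mathcal X=(\mathcal G\times\mathfrak z)/Z$. Let $\mathcal Y$ be the Banach space of $G$-invariant two-forms $\beta$ with $\beta$ and $d\beta$ in $C^{3,\alpha}$. Writing $e=e_t^0R$, define
$$\Psi:\mathcal X\times[0,1]\to\mathcal Y,\qquad\Psi([R,q],t)=*_{g_t}\big(\tau(e)+eq\big)^\flat .$$
By (2.2), this map takes values in $\mathcal Y$ and is smooth. Since $\int\langle\tau,eq\rangle=\int\operatorname{div}(eq)=0$, its zeros have $q=0$ and $\tau=0$. The zeros with $H>0$ form an open and closed subset $\mathcal Z$ of the zero set. By Lemma 2.2 and Theorem C(b), $\mathcal Z$ is compact.

*Fredholm property.* Under $\dot e_i=v\times e_i$ we have $\dot AX=\nabla_Xv+v\times AX$. At a zero this gives
$$\dot\tau=\mathcal Lv:=\operatorname{curl}v+Pv .$$
Write $v=\nabla f+v_0$ with $\operatorname{div}v_0=0$. Describe an element of the target by its divergence-free part and its divergence. Up to a compact operator, $\mathcal L$ is then
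$$(v_0,f)\longmapsto\big(\operatorname{curl}v_0,\ Lf+\operatorname{div}(Pv_0)\big).$$
This triangular operator is an isomorphism, by Hodge theory on $S^3$ and Schauder theory for $L$ on functions of mean zero. It commutes with $G$. Hence $\Psi(\cdot,t)$ is Fredholm near $\mathcal Z$, of index $\dim\mathfrak z-\dim Z=0$.

*The initial zero.* By Proposition 5.1, $\mathcal Z$ has exactly one point at $t=0$. There $\mathcal L=\operatorname{curl}+2$. Its kernel is the three-dimensional eigenspace spanned by the Hopf fields $e_i^0$. If $\mathcal Lv+e^0\dot q=0$, self-adjointness gives $\dot q=0$. Then $v$ is an invariant combination of the $e^0_i$, so it is tangent to the $Z$-orbit. This zero is therefore nondegenerate.

*Continuation.* Fredholm maps are locally proper. Choose a neighbourhood of $\mathcal Z$ on whose closure $\Psi$ is proper and has no other zeros. By the Sard–Smale theorem [Sm], there are regular values arbitrarily close to $0$. Their preimages in this neighbourhood are compact one-manifolds with exactly one boundary point at $t=0$. Each therefore has a boundary point at $t=1$. By properness, $\Psi(\cdot,1)$ has a zero.

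The corresponding frame is smooth by Lemma 2.2. It is equivariant, so $A$ is $G$-invariant. $\square$

**Proof of Corollary B.** By [Ha], the universal cover of $M$ is $S^3$. Deck transformations preserve orientation, since they act freely. Theorem A gives a solenoidal frame on the cover, which is analytic by Lemma 2.2.

By [Br, Theorem 1], this frame is induced by a hyperkähler metric. In normal coordinates this metric has the form $dr^2+h_r$ on $S^3\times(-\varepsilon,\varepsilon)$, with $h_0=g$ and second fundamental form $\pm A$. The Ricci-flat equations determine the analytic family $h_r$ uniquely from these data [AMM]. The data are invariant under the deck group, so the metric descends. $\square$

## 6. Failure of compactness for nonnegative Ricci curvature

Consider $S^2\times S^1$ with the metric $dr^2+\sin^2r\,d\varphi^2+dt^2$, where $t\in\mathbb R/2\pi\mathbb Z$. It has $\mathrm{Ric}\ge0$ and $\mathrm{scal}=2$. For an even integer $n$, define $\theta(r)$ by $\theta(0)=0$ and
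$$e^{i\theta}=\frac{\cos r+i\sqrt{1+n^2}\,\sin r}{1-in\sin r}.$$
With $E=\partial_\varphi/\sin r$, put
$$e_3=\sin\theta\,E+\cos\theta\,\partial_t,\qquad e_1+ie_2=e^{i(\varphi-nt)}\big(\partial_r+i(\cos\theta\,E-\sin\theta\,\partial_t)\big).$$

This frame is smooth at the poles, because $\theta$ is odd about $r=0$ and $\theta-\pi$ is odd about $r=\pi$. Clearly $\operatorname{div}e_3=0$. The equation $\operatorname{div}(e_1+ie_2)=0$ reads $\cos\theta+n\sin r\sin\theta=\cos r$, which holds by construction.

All these frames are homotopic: deform $\theta$ linearly to $r$, and use $\pi_1(SO(3))=\mathbb Z/2$. However $|A\partial_t|=|n|$ is unbounded. So in Theorem C(b) the hypothesis $\mathrm{Ric}>0$ cannot be weakened to $\mathrm{Ric}\ge0$ and $\mathrm{scal}>0$.
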